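# The exact quantization condition for local ℙ²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the exact quantization condition conjectured by Wang, Zhang and Huang, following Grassi, Hatsuda and Mariño, for the infinite order operator $e^x+e^y+e^{-x-y}$, where $[x,y]=i\hbar$. It holds for every $\hbar>0$ and every eigenvalue. It replaces the logarithmic Weyl law by an exact convergent formula, whose coefficients are the Betti numbers of moduli spaces of sheaves on $\mathbb P^2$. We also prove that the spectrum is simple and obeys an exact duality $\hbar\leftrightarrow4\pi^2/\hbar$.

## 1. Introduction

### Background

Pilipović, Prangoski and Vindas [PPV1] proved Weyl laws of logarithmic type for hypoelliptic operators of infinite order with sub-exponential symbols. Such a law determines $\log\lambda_n$ only up to a factor $1+o(1)$. The examples from physics cited in their sequel [PPV2] are quantized mirror curves, whose symbols grow exponentially. The basic one is
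$$O_\hbar=e^x+e^y+e^{-x-y},\qquad y=-i\hbar\,\frac d{dx},$$
defined on $L^2(\mathbb R)$ as a sum of quadratic forms. It is the Weyl quantization of the function $W=e^x+e^y+e^{-x-y}$, whose level sets are the mirror curves of local $\mathbb P^2$. Let $\lambda_0\le\lambda_1\le\cdots$ be its eigenvalues and $N(\lambda)$ their counting function.

Kashaev and Mariño [KM] proved that $O_\hbar^{-1}$ is of trace class. Laptev, Schimmer and Takhtajan [LST] proved that $N(\lambda)\sim\frac9{4\pi\hbar}\log^2\lambda$; see [R] for further bounds on Riesz means.

Grassi, Hatsuda and Mariño [GHM] conjectured that the enumerative geometry of local $\mathbb P^2$ gives the spectrum exactly. Wang, Zhang and Huang [WZH] put the quantization condition in the closed form proved here; see also [H]. At $\hbar=2\pi$, Doran, Kerr and Sinha Babu [DKS] related the spectrum to zeros of a normal function. Kashaev and Sergeev [KS] studied non-real $\hbar$, and Zakany [Z] proposed eigenfunctions for rational $\hbar/2\pi$. To my knowledge, the conjecture for general real $\hbar$ has rested on numerical and formal evidence.

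### Statement

Throughout,
$$q^\alpha=e^{i\alpha\hbar},\qquad \beta=2\pi/\hbar,\qquad \tilde\hbar=4\pi^2/\hbar .$$
Call $\hbar$ *Diophantine* if $|1-q^k|\ge ck^{-M}$ for some $c,M>0$ and all $k\ge1$. These values are dense and are preserved by $\hbar\mapsto\tilde\hbar$.

**The quantum mirror map.** The operators $e^{jx+ky}$ with $j,k\in\mathbb Z$ span a twisted group algebra of $\mathbb Z^2$. Let $\tau$ be its trace, the coefficient of $1$, and put $c_n(\hbar)=\tau(W^n)$. This number is real, and it is a sum of $c_n(0)$ terms $q^\alpha$ with $|\alpha|\le n^2$. Here $c_{3k}(0)=(3k)!/k!^3$, and $c_n=0$ unless $3\mid n$. For $\lambda\ge3$ set
$$t(\lambda,\hbar)=3\log\lambda-3\sum_{n\ge1}\frac{c_n(\hbar)}{n\lambda^n},\qquad t_c=t(3,0)=2.907\ldots$$
Then $t(\lambda,\hbar)\ge t(\lambda,0)>t_c$ for $\lambda>3$. In the regular representation, $W$ is a sum of three unitaries and $\tau$ is a state. Hence $\lambda\partial_\lambda t=3\operatorname{Re}\tau\big((1-W/\lambda)^{-1}\big)>0$ for $\lambda>3$.

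**The quantization function.** Let $M_d$ be the moduli space of stable sheaves on $\mathbb P^2$ with Hilbert polynomial $n\mapsto dn+1$. It is smooth and projective of dimension $d^2+1$, and has no odd cohomology. Put
$$\Omega_d(\hbar)=\sum_jb_{2j}(M_d)\,q^{\,j-(d^2+1)/2},\qquad e_d=\Omega_d(0).$$
The function $\Omega_d$ is even. These polynomials give the mathematical definition of the Nekrasov–Shatashvili limit of local $\mathbb P^2$ [BFGW]. For Diophantine $\hbar$ define
$$f(t,\hbar)=3\sum_{d,k\ge1}(-1)^{(k-1)d}\,\frac dk\,\frac{\Omega_d(k\hbar)}{2\sin(k\hbar/2)}\,e^{-kdt},$$
$$\mathcal B(t,\hbar)=\frac{t^2}{2\hbar}-\frac{\pi^2}{2\hbar}-\frac\hbar8+f(t,\hbar)+f(\beta t,\tilde\hbar).$$

> **Theorem.** The function $\mathcal B$ extends continuously to
> $$\mathcal U=\{(t,\hbar):\hbar>0,\ \min(t,\beta t)>t_c\}.$$
> For every $\hbar>0$ the eigenvalues of $O_\hbar$ are simple and larger than $3$. The numbers $t_n(\hbar)=t(\lambda_n,\hbar)$ satisfy $(t_n(\hbar),\hbar)\in\mathcal U$ and
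> $$\mathcal B(t_n(\hbar),\hbar)=2\pi\left(n+\tfrac12\right),\qquad t_n(4\pi^2/\hbar)=\frac{2\pi}{\hbar}\,t_n(\hbar)\qquad(n=0,1,2,\dots).$$

We shall see that $\mathcal B$ is increasing for large $t$, and that its non-polynomial part is exponentially small. This gives an exact Weyl law.

> **Corollary.** Fix $\hbar>0$. For all sufficiently large $\lambda$,
> $$N(\lambda)=\left\lfloor\frac{\mathcal B(t(\lambda,\hbar),\hbar)}{2\pi}+\frac12\right\rfloor .$$
> In particular, for some $c>0$,
> $$\log\lambda_n=\tfrac13\sqrt{4\pi\hbar(n+\tfrac12)+\pi^2+\tfrac14\hbar^2}+O(e^{-c\sqrt n}).$$

We do not prove the further conjecture of [GHM] on the full Fredholm determinant. Nor do we show that $\mathcal B$ is monotone on all of $\mathcal U$, so additional roots in a bounded range of $t$ are not excluded.

### Method

For Diophantine $\hbar$, we show that each eigenfunction satisfies a second difference equation (§3). This is Faddeev's modular duality [F], used for non-real $\hbar$ in [KS]. We construct a Floquet solution that converges up to a turning point (§4). We then compute the amplitude of the eigenfunction at that point in two ways, by a radial limit and by a Fourier transform. Equating the results gives the quantization condition in terms of a reflection phase (§5).

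In §6 we identify this phase using Bousseau's scattering diagram. That step is a version of the formal quantum period conjecture of [ACDKV], of which a proof by Gross–Siebert methods has been announced [S]. In §7 we pass to all $\hbar$ and determine the quantum numbers.

## 2. The function $\mathcal B$

Put
$$P(Q)=3\sum_{d,k\ge1}(-1)^{(k-1)d}\,\frac{d\,e_d}{k^2}\,Q^{kd},\qquad Y=1+(Q\partial_Q)^2P,$$
$$Q_0(z)=z\exp\sum_{k\ge1}\frac{(3k)!}{k\,k!^3}z^k .$$
The numbers $(-1)^{d-1}e_d$ are the genus zero Gopakumar–Vafa invariants of local $\mathbb P^2$ (see [B2]). The genus zero mirror theorem [LLY, CKYZ] therefore says the following. Near $z=0$, with $Q=Q_0(z)$ and $\theta=z\partial_z$, the functions $1$, $\log Q$ and $\frac12\log^2Q+P(Q)$ are annihilated by $[\theta^2-3z(3\theta+1)(3\theta+2)]\theta$, and
$$Y(Q_0(z))=\frac1{(1-27z)\,{}_2F_1(\frac13,\frac23;1;27z)^3}.\tag{1}$$

Let $V(\lambda)$ be the area of $\{W\le\lambda\}\subset\mathbb R^2$. We have $\iint W^{-s}\,dx\,dy=\Gamma(s/3)^3/(3\Gamma(s))$. By Mellin inversion, $V$ solves the same differential equation in $z=\lambda^{-3}$, with leading terms $\frac12\log^2z-\frac12\pi^2$. Thus, for large $\lambda$,
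$$V(\lambda)=\tfrac12t^2-\tfrac12\pi^2+P(e^{-t}),\qquad t=t(\lambda,0).\tag{2}$$

**Proposition 1.**

1. $\limsup e_d^{1/d}\le e^{t_c}$. Consequently (2) holds for all $\lambda>3$, and for Diophantine $\hbar$ the series $f(t,\hbar)$ converges for $t>t_c$.
2. $\mathcal B$ and $\partial_t\mathcal B$ extend continuously to $\mathcal U$. For fixed $\hbar$, the non-polynomial part of $\mathcal B$ and its derivative are $O(e^{-ct})$ as $t\to\infty$.
3. For $t>t(3,2\pi)$ we have $\partial_t\mathcal B(t,2\pi)>0$ and $\mathcal B(t,2\pi)>-\pi/2$.
4. Along a sequence $\hbar\to0$ we have $\mathcal B(t(\lambda,\hbar),\hbar)=V(\lambda)/\hbar+O(\hbar)$, locally uniformly in $\lambda>3$.

*Proof.* (1) The map $Q_0$ is an analytic diffeomorphism of $[0,1/27)$ onto $[0,e^{-t_c})$. By formula (1), $P$ continues analytically along the latter interval.

Let $R_0$ be the radius of convergence of $\sum d\,e_dQ^d$. It is positive by Möbius inversion. Suppose $R_0<e^{-t_c}$. The terms of $P$ with $k\ge2$ converge for $|Q|<\sqrt{R_0}$, so $\sum d\,e_dQ^d$ is analytic at $R_0$. This contradicts Pringsheim's theorem.

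(2) Put
$$G_d(s)=\frac{\pi\,\Omega_d(\hbar s)\,\Omega_d(2\pi s)\,e^{-dts}}{2e_d\,s\,\sin(\pi s)\sin(\hbar s/2)} .$$
Since $\Omega_d(2\pi k)=(-1)^{k(d+1)}e_d$, the residues at $s=k$ and $s=\beta k$ give
$$f(t,\hbar)+f(\beta t,\tilde\hbar)=3\sum_d(-1)^dd\,\frac1{2\pi i}\oint G_d(s)\,ds.\tag{3}$$
Here we choose $s_0<\min(1,\beta)$ with $s_0t>t_c$, and integrate around the half-strip $\operatorname{Re}s>s_0$, $|\operatorname{Im}s|<d^{-2}$.

On this contour each factor $\Omega_d$ is $O(e_d)$, and each sine has modulus at least $cd^{-2}$. The $d$-th term of (3) is therefore $O(d^5e_de^{-s_0d\operatorname{Re}t})$, locally uniformly in real $\hbar$ and complex $t$. The assertions follow from part 1.

(3) At $\hbar=2\pi$, the double poles in (3) give
$$2\pi\mathcal B=\tfrac12t^2-\pi^2-(1-t\partial_t)P(-e^{-t}),\qquad 2\pi\,\partial_t\mathcal B=t\,Y(-e^{-t}).$$
Since $c_{3k}(2\pi)=(-1)^kc_{3k}(0)$, we have $-e^{-t(\lambda,2\pi)}=Q_0(-\lambda^{-3})$. For $z<0$, Pfaff's transformation turns formula (1) into
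$$Y={}_2F_1\left(\tfrac13,\tfrac13;1;\tfrac{27z}{27z-1}\right)^{-3}\in(0,1).$$
So $\partial_t\mathcal B>0$. Also $2\pi\mathcal B-\frac12t^2+\pi^2$ decreases to $0$, and is therefore positive.

(4) Take $\beta=M+\sqrt2$ with integers $M\to\infty$. Then $|\sin(k\tilde\hbar/2)|\ge c/k$ and $|\sin(k\hbar/2)|\ge c/(\beta k)$, with $c$ independent of $M$. Hence $f(\beta t,\tilde\hbar)$ and the terms of $f(t,\hbar)$ with $k>\beta/2$ are exponentially small. For $k\le\beta/2$,
$$\frac{\Omega_d(k\hbar)}{2\sin(k\hbar/2)}=\frac{e_d}{k\hbar}\big(1+O(k^2\hbar^2d^4)\big).$$
Thus $f(t,\hbar)=P(e^{-t})/\hbar+O(\hbar)$. Finally $t(\lambda,\hbar)=t(\lambda,0)+O(\hbar^2)$, and we apply formula (2). ∎

## 3. Eigenfunctions and modular duality

### Symmetries and quadratic forms

Write $\ell_1=x$, $\ell_2=y$, $\ell_3=-x-y$, and $F^*(x)=\overline{F(\bar x)}$. Define
$$RF(x)=\frac{e^{i\pi/12}e^{-ix^2/2\hbar}}{\sqrt{2\pi\hbar}}\int e^{-ixs/\hbar}F(s)\,ds,\qquad \sigma F=e^{-ix^2/2\hbar}F^*.\tag{4}$$
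The unitary $R$ permutes the $\ell_j$ cyclically. It fixes the normalized Gaussian $g=C\exp(ie^{2\pi i/3}x^2/2\hbar)$, so $R^3=1$. The antiunitary involution $\sigma$ fixes $\ell_1$ and exchanges $\ell_2$ and $\ell_3$.

As in [LST], let $g_w$, $w\in\mathbb R^2$, be the phase space translates of $g$. For a real linear form $\ell$ and any $F\in L^2$, Plancherel's theorem gives
$$\int e^{\ell(w)}|\langle F,g_w\rangle|^2\frac{dw}{2\pi\hbar}=\rho_\ell\|e^{\ell/2}F\|^2,\qquad \langle e^\ell g_w,g_w\rangle=\rho_\ell e^{\ell(w)}.\tag{5}$$
Here $\rho_\ell=\langle e^\ell g,g\rangle$. For each $\ell_j$ it equals $\rho=e^{\hbar/(2\sqrt3)}$. We use the following standard consequences.

- Since $W\to\infty$, the resolvent is compact. For a unit vector in the form domain, Jensen's inequality gives $\sum\langle e^{\ell_j}\rangle>\sum e^{\langle\ell_j\rangle}\ge3$. So $\lambda_0>3$.
- The span $\mathcal G$ of the $g_w$ is invariant under every $e^\ell$. It is a form core: truncate the reproducing formula, noting that the Gaussian reproducing kernel is bounded on $L^2(W\,dw)$.
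- Each $\lambda_n$ is continuous in $\hbar$. After a dilation the forms become $\sum\|e^{b\ell_j/2}F\|^2$, with fixed $\ell_j$ and varying $b$. Min–max on $\mathcal G$ gives upper semicontinuity. Uniform compactness and Fatou's lemma in (5) give lower semicontinuity.
- The Berezin–Lieb inequalities hold (see [LST, §2]):
$$\int(L-\rho W)_+\frac{dw}{2\pi\hbar}\le\sum_n(L-\lambda_n)_+\le\int(L-W/\rho)_+\frac{dw}{2\pi\hbar}.\tag{6}$$

### The difference equation

The eigenvalue equation is formally
$$F(x-i\hbar)+q^{-1/2}e^{-x}F(x+i\hbar)=(\lambda-e^x)F(x).\tag{7}$$
Its solutions are preserved by $\sigma$. Define
$$\mathcal L\xi=\xi(x+i\hbar)+q^{1/2}e^{-x}\xi(x-i\hbar)+(e^x-\lambda)\xi(x),$$
$$[F,\xi]=F(x-i\hbar)\xi(x)-q^{1/2}e^{-x}F(x)\xi(x-i\hbar).$$
If $F$ solves (7), then $\mathcal LF^*=0$, and Green's formula holds:
$$[F,\xi](x+i\hbar)-[F,\xi](x)=F(x)\,\mathcal L\xi(x).\tag{8}$$
Let $\operatorname{Cas}(F,G)=F(x-i\hbar)G(x)-F(x)G(x-i\hbar)$ be the Casoratian. Then $[F,G^*]=e^{ix^2/2\hbar}\operatorname{Cas}(F,\sigma G)$. So $e^{ix^2/2\hbar}\operatorname{Cas}(F,G)$ is $i\hbar$-periodic for any two solutions $F,G$.

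**From here to the end of §6, $\hbar$ is Diophantine.** The function
$$E(Z)=\exp\sum_{k\ge1}\frac{Z^k}{k(1-q^{-k})}=\sum_{n\ge0}E_nZ^n,\qquad E_n=\prod_{j=1}^n(1-q^{-j})^{-1},$$
is then holomorphic for $|Z|<1$, and $E(q^{-1}Z)=(1-Z)E(Z)$. In particular $E_n=O(e^{\epsilon n})$ for every $\epsilon>0$. Set $E_n=0$ for $n<0$, and put $\nu=(1+\beta)/2$.

**Lemma 2.** Every eigenfunction $\psi$ of $O_\hbar$ is entire and solves (7). It lies in the domain of $e^{\alpha x+\gamma y}$ whenever
$$\alpha+\gamma<\nu,\qquad\alpha-2\gamma<\nu,\qquad\gamma-2\alpha<\nu.\tag{9}$$
For these $(\alpha,\gamma)$, the function $e^{\alpha x}\psi(x-i\hbar\gamma)$ is bounded on $\mathbb R$, locally uniformly in $(\alpha,\gamma)$.

*Proof.* By (5) and Hölder's inequality, the set of $\ell$ with $\psi\in D(e^\ell)$ is convex. It contains each $\ell_j/2$, hence a neighbourhood of $0$. So $\psi$ is holomorphic and bounded in some strip $|\operatorname{Im}x|\le\delta$.

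Test the weak equation against $G(x)e^{-ipx}$, where $G=e^{-(x-x_0)^2}$. This gives $e^{\hbar p}\hat h_1+e^{-\hbar p}\hat h_2=\hat h_3$ for the Fourier transforms of
$$h_1=G(x+i\hbar)\psi,\qquad h_2=q^{1/2}e^{-x}G(x-i\hbar)\psi,\qquad h_3=(\lambda-e^x)G\psi .$$
All three transforms are $O(e^{C|x_0|-\delta|p|})$. The identity improves $\delta$ to $\delta+\hbar$ for $\hat h_1$ when $p>0$, and for $\hat h_2$ when $p<0$. Thus $\psi$ continues to $|\operatorname{Im}x|<\delta+\hbar$ and satisfies (7). Taking $x_0=\operatorname{Re}x$ gives exponential bounds. By (7), $\psi$ is entire, with at most exponential growth in each horizontal strip.

The function
$$F_1=e^{ix^2/2\hbar-\nu x}\sum_{n\ge0}\chi_ne^{-nx}$$
solves (7) if $\chi_0=1$ and $(1-q^n)\chi_n=\lambda\chi_{n-1}+q^{3/2-n}\chi_{n-3}$. By induction $|\chi_n|\le(\lambda+4)^n|E_n|$, so the series converges for large $\operatorname{Re}x$. Put $F_2=\sigma F_1$. Then $\operatorname{Cas}(F_1,F_2)=F_1F_2(-e^x+O(1))$. Cramer's rule gives, for large $\operatorname{Re}x$,
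$$\psi=F_1\,p_1(e^{-\beta x})+F_2\,p_2(e^{-\beta x}).\tag{10}$$
The $p_j$ are holomorphic in a punctured disc. By the exponential bounds they have at most poles at $0$.

Suppose the larger pole order is $M\ge1$. Then on the real axis
$$e^{x/2}\psi=e^{(M-1/2)\beta x}\big(C_1e^{ix^2/2\hbar}+C_2e^{-ix^2/\hbar}+o(1)\big),\qquad(C_1,C_2)\ne0 ,$$
which is not square integrable. Hence the $p_j$ are holomorphic at $0$, and $\psi=O(e^{-\nu x})$ as $x\to+\infty$.

The same applies to $R^{\pm1}\psi$. So $\psi\in D(e^{b\ell_j})$ for $0\le b<\nu$ and each $j$. Convexity gives the triangle (9), with locally bounded norms. The mean value property gives the pointwise bounds. ∎

Let $\tilde O$ be the form sum of the $e^{\beta\ell_j}$. In the variable $\beta x$ it is $O_{\tilde\hbar}$. Its eigenfunctions therefore satisfy the *dual equation*, which has shifts $\pm2\pi i$ and $i\hbar$-periodic coefficients. A tilde marks objects belonging to this equation.

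**Lemma 3.** The operators $O_\hbar$ and $\tilde O$ have a common orthonormal eigenbasis.

*Proof.* By symmetry assume $\beta<1$, so that $\beta<\nu$. Let $\psi\in\ker(O_\hbar-\lambda)$. By Lemma 2, $\psi\in D(\tilde O)$ and $\tilde O\psi=\sum e^{\beta\ell_j}\psi$.

The dual difference operator maps $F_1\,p(s)$, where $s=e^{-\beta x}$, to
$$F_1\cdot\left(\frac{p(s)-p(\tilde qs)}s-\tilde q^{-3/2}s^2p(\tilde q^{-1}s)\right).$$
This preserves holomorphy at $s=0$. Conjugating by $\sigma$ gives the same conclusion for $F_2$. By (10), $\tilde O\psi=O(e^{-\nu x})$ at $+\infty$, and so $\tilde O\psi\in D(e^{x/2})$.

Applying this also to $R^{\pm1}\psi$ shows that $\tilde O\psi$ lies in the form domain of $O_\hbar$. The two operators commute on the form core $\mathcal G$, so $\tilde O\psi\in\ker(O_\hbar-\lambda)$. Now diagonalize $\tilde O$ on each of these finite-dimensional spaces. ∎

## 4. A Floquet solution

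Let $b(B)=q^{-1}B+q^{1/2}+q^{-1/2}+qB^{-1}$. Define a power series $h$ in $z$ by
$$h(B)=1+z\,b(B)\,h(B)h(q^{-1}B)h(q^{-2}B).$$
Compare it with the series solving $h=1+\epsilon h^3$, which converges to a value at most $3/2$ for $0\le\epsilon\le4/27$. This shows that $h$ is holomorphic, with $|h-1|\le\frac12$, on the set $|z|(2+|B|+|B|^{-1})<4/27$. Write $\log h=\sum\gamma_k(z)B^k$ and set
$$\Lambda=e^{\gamma_0},\qquad Q=z\Lambda^3,\qquad K(B)=\exp\sum_{k\ne0}\frac{\gamma_kB^k}{1-q^k}=\sum_k\kappa_kB^k .$$

For $|z|<1/27$ the function $K$ is holomorphic near $|B|=1$. So the $\kappa_k$ decay exponentially, locally uniformly in $z$. Also $\kappa_0=1+O(z)$ and $\kappa_k=O(z^{|k|})$. For real $z$ the function $h$ is positive on $|B|=1$, which gives $\Lambda>0$ and $\kappa_{-k}=\bar\kappa_k$. Since $K(qB)=\Lambda K(B)/h(B)$,
$$K(qB)+Q\,b(B)K(q^{-2}B)=\Lambda K(B).\tag{11}$$

Put $\phi_k(Z)=q^{k^2/2}Z^{-k}E(q^{-k}Z)$. The functional equation of $E$ gives
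$$Z\phi_k(Z)+\phi_k(q^{-1}Z)=q^k\phi_k(Z),$$
$$q^{-1/2}Z^{-1}\phi_k(qZ)=q^{-2k}\big(q^{-1}\phi_{k+1}+(q^{1/2}+q^{-1/2})\phi_k+q\phi_{k-1}\big)(Z).$$
For $|Z|$ slightly less than $1$, define
$$\phi=\sum_k\kappa_k\phi_k=\sum_nr_nZ^n,\qquad r_n=\sum_k\kappa_kq^{-k^2/2-kn}E_{n+k}.$$
By (11), $Z\phi(Z)+\phi(q^{-1}Z)+Qq^{-1/2}Z^{-1}\phi(qZ)=\Lambda\phi(Z)$. Equivalently,
$$r_{n-1}+q^{-n}r_n+Qq^{n+1/2}r_{n+1}=\Lambda r_n.\tag{12}$$

We also need Euler's series
$$\Psi(B)=\sum_{n\ge0}q^{-n^2/2}E_nB^n=\exp\sum_{k\ge1}\frac{(-1)^{k-1}B^k}{k(q^{k/2}-q^{-k/2})}.\tag{13}$$
Since $\sum q^{-n^2/2}r_nB^n=K(1/B)\Psi(B)$, the sequence $(r_n)$ is never identically zero.

For $\lambda>3$ we take $z=\lambda^{-3}$ and put $A=e^a=\lambda/\Lambda$. Thus $Q=A^{-3}$.

**Lemma 4.** Let $\lambda>3$.

1. $3a=t(\lambda,\hbar)$. In particular $a>0$.
2. There is a unimodular function $S$, real-analytic in $z\in[0,1/27)$, such that
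$$\bar r_{-n}=S\,Q^nq^{n^2/2}r_n\qquad(n\in\mathbb Z).\tag{14}$$
3. For every $n\in\mathbb Z$, $\phi(q^nZ)/E(Z)\to\bar r_n$ as $Z\uparrow1$ along the real axis.

*Proof.* (1) Work in the twisted group algebra with formal series in $1/\lambda$, and write $u=e^x$, $v=e^y$. We have $r_0=1+O(z)$, and $r_{-n}=O(z^n)$ for $n\ge0$. Hence $\Phi(u)=\phi(u/A)$ is such a series, equal to $1+O(1/\lambda)$. Write
$$\Phi(u)^{-1}(1-W/\lambda)\Phi(u)=\alpha_1(u)v+\alpha_0(u)+\alpha_{-1}(u)v^{-1}.$$
Equation (12) says that $\alpha_1A+\alpha_0+\alpha_{-1}A^{-1}=0$. The right side therefore factors as
$$(-A\alpha_1+\alpha_{-1}v^{-1})(1-v/A),\qquad -A\alpha_1=\frac A\lambda\,\frac{\Phi(q^{-1}u)}{\Phi(u)}.$$
Since $\tau$ is a trace, $\tau\circ\log$ is additive on products of series $1+O(1/\lambda)$. We obtain $\tau\log(1-W/\lambda)=\log(A/\lambda)$. Both sides are holomorphic for $|\lambda|>3$, which proves the claim.

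(2) The functions $r'_n(z)=Q^{-n}q^{-n^2/2}\,\overline{r_{-n}(\bar z)}$ are holomorphic for $|z|<1/27$, and they also solve (12). Put $D_n=r_nr'_{n+1}-r_{n+1}r'_n$. Then $D_{n-1}=Qq^{n+1/2}D_n$. So $D_0$ vanishes to infinite order at $z=0$, and hence identically.

Thus $r'=Sr$ with $S=r'_0/r_0$. This meromorphic function has modulus one on the real axis, so it has no poles there.

(3) For $j\ge0$ we have $E(q^jZ)/E(Z)=\prod_{l=1}^j(1-q^lZ)^{-1}$. For $j<0$ the ratio is $\prod_{l=0}^{|j|-1}(1-q^{-l}Z)$. In both cases it tends to $\bar E_j$.

For $1-\delta\le Z<1$,
$$Z^{1/2}|1-q^l|\le|1-q^lZ|\le\delta+|1-q^l| .$$
Use the bound on $E_j$ when $j\ge0$. When $j<0$, use equidistribution and $\int_0^{2\pi}\log|1-e^{i\theta}|\,d\theta=0$. For any $\epsilon>0$ and small enough $\delta$, the ratios are then uniformly $O(e^{\epsilon|j|})$. Dominated convergence gives the limit $\sum_k\kappa_kq^{k^2/2-nk}\bar E_{n-k}$. This equals $\bar r_n$, because $\kappa_{-k}=\bar\kappa_k$. ∎

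By (14), the Laurent series $\phi$ converges on the whole annulus $Q<|Z|<1$. So
$$\psi_+(x)=e^{iax/\hbar}\phi(Z),\qquad Z=e^{x-a},$$
is a nonzero solution of (7) in the strip $\Sigma=\{-2a<\operatorname{Re}x<a\}$.

## 5. The connection formula

**Proposition 5.** The eigenvalues of $O_\hbar$ and $\tilde O$ are simple. For a common eigenfunction, the parameters of §4 satisfy $\tilde a=\beta a$ and
$$(S\tilde S)^3\exp\left(\frac{9ia^2}{2\hbar}-\frac{i\pi}4(\beta+\beta^{-1})\right)=-1.\tag{15}$$

*Proof.* The statement is symmetric in $\hbar$ and $\tilde\hbar$, so assume $\beta>1$. Then $\nu>1$. Let $\psi\ne0$ be a common eigenfunction, with eigenvalues $\lambda$ and $\tilde\lambda$. Put
$$\omega=[\psi,\psi_+^*],\qquad\tilde Z=e^{\beta(x-a)} .$$
By (8), $\omega$ is holomorphic and $i\hbar$-periodic on $\Sigma$.

**Step 1. If $\omega\not\equiv0$, then $\tilde a=\beta a$ and $\omega=C_\psi\tilde\phi(\tilde Z)$ for a constant $C_\psi$.**

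The function $e^{iax/\hbar}\omega$ is a combination of $\psi(x)$ and $\psi(x-i\hbar)$ with $2\pi i$-periodic coefficients. It therefore solves the dual equation. So does $\tilde\psi_+=e^{ia'x/\hbar}\tilde\phi(e^{\beta(x-a')})$, where $a'=\tilde a/\beta$.

Their dual Casoratian has the form $e^{i(a+a')x/\hbar}p(e^{\beta x})$, with $p$ holomorphic near the unit circle. Its product with $e^{ix^2/2\hbar}$ is $2\pi i$-periodic. This means $p(\tilde qs)=Cs\,p(s)$ for some $C\ne0$. The moduli of the Laurent coefficients of $p$ then form a two-sided geometric progression, and convergence forces $p=0$.

Consequently the meromorphic function $M(e^{\beta x})=\omega(x)/\tilde\phi(e^{\beta(x-a')})$ satisfies $M(\tilde qs)=e^{\beta(a-a')}M(s)$. It has no poles, since they would accumulate under the irrational rotation. Comparing Laurent coefficients shows that $a=a'$ and that $M$ is constant.

**Step 2. The radial limit.**

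For an entire solution $F$ of (7), define its amplitude at the turning point by
$$J(F)=r_0F(a-i\hbar)-q^{1/2}A^{-2}r_1F(a).$$
Lemma 4(3) gives
$$\lim_{x\uparrow a}\frac{[F,\psi_+^*](x)}{E^*(Z)}=e^{-ia^2/\hbar}J(F).\tag{16}$$
Using (7) at $x=a$, the conjugate of (12) at $n=0$, and (14), we also get
$$S\,J(F)=q^{-1/2}\big(A^{-2}\bar r_1F(a)-A^{-1}\bar r_0F(a+i\hbar)\big)=-e^{-ia^2/2\hbar}\,\overline{J(\sigma F)}.\tag{17}$$

Next we claim that
$$\Gamma_0:=\lim_{x\uparrow a}\frac{\tilde E(\tilde Z)}{E^*(Z)}=\beta^{-1/2}\exp\left(\frac{i\pi}4-\frac{i\pi}{12}(\beta+\beta^{-1})\right).\tag{18}$$
For $x=a-\epsilon$, the ratio equals $\big(\frac{1-Z}{1-\tilde Z}\big)^{1/2}e^{-iI(\epsilon)/2}$, where
$$I(\epsilon)=\sum_{k\ge1}\frac{\cot(k\hbar/2)e^{-k\epsilon}+\cot(k\tilde\hbar/2)e^{-k\beta\epsilon}}k .$$
By residues, for small $\delta>0$,
$$I(\epsilon)=-\frac1{2i}\int_{\delta-i\infty}^{\delta+i\infty}\frac{1+\cot(\pi s)\cot(\hbar s/2)}s\,e^{-\epsilon s}\,ds .$$
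The integrand decays exponentially. At $\epsilon=0$ it is odd, with residue $1-\frac13(\beta+\beta^{-1})$ at the origin. Hence $I(0^+)=-\frac\pi2+\frac\pi6(\beta+\beta^{-1})$, which proves (18).

The translates $\psi^{(m)}(x)=\psi(x+2\pi im)$ solve (7), and $[\psi^{(m)},\psi_+^*]=e^{-m\beta a}\omega(x+2\pi im)$. If $\omega\not\equiv0$, then Step 1, (16), (18) and the dual of Lemma 4(3) give
$$J(\psi^{(m)})=C_\psi\,\Gamma_0\,e^{ia^2/\hbar}e^{-m\beta a}\,\overline{\tilde r_m}.\tag{19}$$

**Step 3. Nonvanishing and simplicity.**

Suppose $\omega\equiv0$. Then $J(\psi^{(m)})=0$ for all $m$, by (16). The function $(\sigma\psi)^{(m)}$ is an $i\hbar$-periodic multiple of $\sigma(\psi^{(-m)})$, so (17) gives $J((\sigma\psi)^{(m)})=0$ for all $m$. By (19) for the common eigenfunction $\sigma\psi$, this forces $[\sigma\psi,\psi_+^*]\equiv0$ as well.

Thus both $\psi/\sigma\psi_+$ and $\psi/\psi_+$ are $i\hbar$-periodic, and so is $\psi_+/\sigma\psi_+$. This means that $M=\phi/\phi^*$ satisfies $M(qZ)=CZM(Z)$. Comparing winding numbers on a circle that avoids the zeros and poles gives a contradiction.

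So $\omega\not\equiv0$ for every common eigenfunction. By Step 1 and the strict monotonicity of $t$, each of $\lambda$ and $\tilde\lambda$ determines the other. By Lemma 3, the two operators then have the same eigenspaces. On each eigenspace the linear functional $\psi\mapsto C_\psi$ is injective, so the eigenvalues are simple. In particular $R\psi=\zeta\psi$ with $\zeta^3=1$.

**Step 4. The Fourier transform.**

Choose integers $m,n$ such that
$$\tilde r_{-m}\ne0,\qquad 1-\nu/2<\mu:=n+m\beta<\nu .$$
This is possible for the following reason. The interval has length greater than $\frac12$ and $\beta$ is irrational, so the inequalities can be met for two consecutive values of $m$. By the recurrence, two consecutive terms of $\tilde r$ cannot both vanish.

Split $\tilde Z^m\psi_+^*=\xi_++\xi_-$, where
$$\xi_+=e^{-iax/\hbar}\tilde Z^m\sum_{k\ge n}\bar r_kZ^k,\qquad \xi_-=e^{-iax/\hbar}\tilde Z^m\sum_{k<n}\bar r_kZ^k .$$
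These are holomorphic for $\operatorname{Re}x<a$ and $\operatorname{Re}x>-2a$ respectively. By (12),
$$\mathcal L\xi_+=-\mathcal L\xi_-=Ae^{-iax/\hbar}\tilde Z^m\big(Qq^{1/2-n}\bar r_nZ^{n-1}-\bar r_{n-1}Z^n\big)=:k(x).$$
Integrate (8) over $(-\infty,0]$ for $\xi_+$, and over $[0,\infty)$ for $\xi_-$. Cauchy's theorem gives
$$\int_{\mathbb R}\psi\,k\,dx=\int_0^{i\hbar}\omega\,\tilde Z^m\,dx=i\hbar\,C_\psi\,\tilde r_{-m}.\tag{20}$$

We must check that the vertical sides at infinity do not contribute. Let $0\le\operatorname{Im}x\le\hbar$ and $X=\operatorname{Re}x$. For every $\epsilon>0$, Lemma 2 gives
$$[\psi,\xi_+]=O\big(e^{(\mu-1+\nu/2-\epsilon)X}\big)\quad(X\to-\infty),$$
$$[\psi,\xi_-]=O\big(e^{(\mu-\nu+\epsilon)X}\big)\quad(X\to+\infty).$$
Both tend to zero for small $\epsilon$. The first integral in (20) converges because $\mu$ and $\mu-1$ lie in $(-\nu/2,\nu)$.

We evaluate that integral using $R\psi=\zeta\psi$ and (4). For $j=n-1$ and $j=n$,
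$$\int_{\mathbb R}\psi\,e^{-iax/\hbar}\tilde Z^mZ^j\,dx=\Gamma_1G_j,$$
where
$$\Gamma_1=\sqrt{2\pi\hbar}\,\zeta\,e^{-i\pi/12+ia^2/2\hbar}e^{-2m\beta a}\tilde q^{-m^2/2},\qquad G_j=A^{-2j}q^{-j^2/2}\psi^{(m)}(a+i\hbar j).$$
The numbers $G_j$ are defined for every integer $j$. By (7) they satisfy
$$G_{j+1}+q^jG_j+Qq^{1/2-j}G_{j-1}=\Lambda G_j .$$
Together with (12), this shows that $A(Qq^{1/2-j}\bar r_jG_{j-1}-\bar r_{j-1}G_j)$ does not depend on $j$. At $j=1$ it equals $S\,J(\psi^{(m)})$, by (17). So (20) becomes
$$i\hbar\,C_\psi\,\tilde r_{-m}=\Gamma_1\,S\,J(\psi^{(m)}).$$

Insert (19). The dual of (14) gives $e^{-3m\beta a}\tilde q^{-m^2/2}\,\overline{\tilde r_m}=\tilde S\,\tilde r_{-m}$. Cancel $C_\psi\tilde r_{-m}$ and use $\sqrt{2\pi\hbar/\beta}=\hbar$. The result is
$$\zeta\,S\tilde S\exp\left(\frac{3ia^2}{2\hbar}-\frac{i\pi}{12}(\beta+\beta^{-1})\right)=e^{i\pi/3}.$$
Cubing gives (15). ∎

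## 6. The reflection phase and sheaves on $\mathbb P^2$

**Proposition 6.** For $\lambda>3$ we have $S^3=e^{if(3a,\hbar)}$.

Both sides are real-analytic in $z\in[0,1/27)$, by Lemma 4 and Proposition 1. It therefore suffices to prove an identity of formal power series in $Q$.

Let $TF(Z)=F(qZ)$, and put
$$X^{(n,j)}=Q^jq^{n(n+3j)/2}Z^nT^{n+3j}.$$
These operators satisfy $X^{(n,j)}X^{(n',j')}=q^{3(n'j-nj')/2}X^{(n+n',j+j')}$. Write
$$X_1=X^{(1,0)},\qquad X_2=X^{(-1,1)},\qquad X_0=X^{(0,1)}=QT^3 .$$

### Bousseau's theorem

Consider rays in the region $\{(\xi,\eta):\eta>-\xi^2/2\}$. A ray with direction vector $\mathbf p\in\mathbb Z^2$ carries a factor $\exp(cX^{\mathbf p})$. A path crossing the ray from the ray's left to its right picks up this factor. The opposite crossing gives the inverse. Later factors are written on the left.

Start with the two tangent half-lines at each point $s_k=(k,-k^2/2)$, $k\in\mathbb Z$. They have directions $\pm(1,-k)$ and carry $\Psi(X^{\pm(1,-k)})$, which by (13) is a product of such factors. Wherever rays meet, add the unique outgoing rays that make the product around that point trivial, and iterate. The direction vector of each new ray is a sum of incoming direction vectors.

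**Theorem (Bousseau [B1], with Maulik–Shen [MS]).** *At each order and at sufficiently large height, the product of the vertical rays with $0<\xi\le1$ is $\Theta(X_0)$, where*
$$\Theta(X)=\exp\sum_{d,k\ge1}(-1)^{(k-1)d}\,\frac dk\,\frac{\Omega_d(k\hbar)}{q^{k/2}-q^{-k/2}}\,X^{kd}.$$

This is the main theorem of [B1] restricted to vertical rays; see also [B2, §5.1]. To translate the notation of [B1], set $(uv)^{1/2}=q^{1/2}$ and $z^{-(n,j)}=(-1)^{n+j+nj}X^{(n,j)}$. Sheaves of degree $d$ and Euler characteristic $\chi$ contribute at $\xi=\chi/d-3/2$, so $d$ values of $\chi$ occur. By [MS], their moduli spaces all have the intersection Betti numbers of $M_d$. Our crossing convention is the one that gives the degree one term its stated sign, since $[X_2,X_1]=(q^{3/2}-q^{-3/2})X_0$.

### Proof of Proposition 6

**Step 1. Which rays occur.** At a point with abscissa $\xi$ on a ray with direction vector $(n,j)$, define the weight $\mathrm w=j+n\xi$. It is the derivative of $\eta+\xi^2/2$ along that vector. It grows by $|n|$ per unit of horizontal distance, and it is additive when new rays are created.

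Initial rays first meet after horizontal distance $\frac12$, where $\eta+\xi^2/2=\frac18$. By induction, all other rays have positive weight and stay at or above this level. Outside these initial segments,
$$\mathrm w\ge|n|\big(1-\operatorname{dist}(\xi,\mathbb Z)\big).\tag{21}$$
Indeed, (21) holds on initial rays after distance $\frac12$. It is preserved by addition. It is preserved by propagation, because $\operatorname{dist}(\xi,\mathbb Z)$ is $1$-Lipschitz.

It follows that a ray meeting the strip $0\le\xi\le1$ has $j\ge0$ and $j+n\ge0$. A ray meeting the line $\xi=0$ has $j\ge|n|$. On the strip, $X^{(n,j)}$ is thus a monomial in $X_1,X_2$ of degree $2j+n\ge\mathrm w$.

A ray of weight at most $M$ is built from at most $2M$ initial rays, all starting within horizontal distance $M$. So only finitely many rays of any given degree meet the strip. Path products in the strip are therefore well defined as power series in $X_1,X_2$, and depend only on the endpoints.

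**Step 2. Two paths.** The diagram is invariant under $(\xi,\eta)\mapsto(\xi+1,\eta-\xi-\frac12)$. On monomials this acts by
$$X^{(n,j)}\mapsto X^{(n,j-n)}=DX^{(n,j)}D^{-1},\qquad DZ^k=Q^{-k}q^{-3k^2/2}Z^k .$$
Let $H$ be the product along the vertical path from just above $s_0$ to infinity, displaced infinitesimally to the right. The corresponding product above $s_1$ is $DHD^{-1}$.

Go from just above $s_0$ to far above $s_1$ in two ways. The first path goes up and then to the right. The second crosses the initial ray $(1,0)$ downwards, passes below the first collision, crosses the initial ray $(-1,1)$ upwards, and then rises from just above $s_1$. Equality of the two products gives
$$DHD^{-1}\,\Psi(X_2)\Psi(X_1)=\Theta(X_0)\,H.\tag{22}$$

**Step 3. Apply (22) to the Floquet solution.** Both sides of (22) act on $\mathbb C[[Z,Q/Z]]$. Put $\kappa=\sum\kappa_kq^{k^2/2}Z^{-k}$. Since $\kappa_k=O(Q^{|k|})$, both $\kappa$ and $D\kappa$ lie in this space. We have $E=\Psi(X_1)1$ and $\phi_k=X_1^{-k}E$, so $\phi=\Psi(X_1)\kappa$.

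Let $\iota$ be the antilinear map that commutes with multiplication by $Q$ and sends $Z^n$ to $Q^nq^{-n^2/2}Z^{-n}$. Direct computation gives $\iota X_1=X_2\iota$. The relation $\kappa_{-k}=\bar\kappa_k$ gives $\iota\kappa=D\kappa$. By (13), $\Psi^*=\Psi^{-1}$.

Equation (14) says that $\iota\phi=S\phi$. It can therefore be written as
$$D\kappa=S\,\Psi(X_2)\Psi(X_1)\kappa .$$
Applying $DHD^{-1}$ and using (22), we get $D(H\kappa)=S\,\Theta(X_0)H\kappa$.

Take the coefficient of $Z^0$. On it, $D$ acts as $1$ and $X_0$ acts as $Q$. This coefficient of $H\kappa$ is $1+O(Q)$, so $S\,\Theta(Q)=1$. Finally $\Theta(e^{-t})^{-3}=e^{if(t,\hbar)}$. ∎

## 7. Proof of the Theorem

**Passing to all $\hbar$.** Let $\hbar$ be Diophantine. By Proposition 5 and Lemma 4(1), corresponding eigenvalues satisfy $t(\tilde\lambda,\tilde\hbar)=\beta\,t(\lambda,\hbar)$. This correspondence is an increasing bijection between the two spectra. Hence $t_n(\tilde\hbar)=\beta t_n(\hbar)$.

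By continuity the identity holds for every $\hbar>0$. Both $t_n(\hbar)$ and $t_n(\tilde\hbar)$ exceed $t_c$, so $(t_n(\hbar),\hbar)\in\mathcal U$.

The function $\hbar\mapsto\mathcal B(t_n(\hbar),\hbar)$ is therefore continuous on $(0,\infty)$. By Propositions 5 and 6 it satisfies $e^{i\mathcal B}=-1$ on a dense set. Thus
$$\mathcal B(t_n(\hbar),\hbar)=2\pi(k_n+\tfrac12)$$
for integers $k_n$ that do not depend on $\hbar$. It remains to show that $k_n=n$. This also gives simplicity for every $\hbar$.

**Lower bound.** Proposition 1(3) gives $k_0\ge0$. Fix $n$ and take a Diophantine $\hbar$ close to $2\pi$. Then $t_n<t_{n+1}$ by Proposition 5. Also $\partial_t\mathcal B>0$ on $[t_n,t_{n+1}]$, by Proposition 1(2) and (3). So $k_{n+1}>k_n$, and $k_n-n$ is nonnegative and nondecreasing.

**Upper bound.** Put $v(\lambda)=V(\lambda)/(2\pi\hbar)$. Since $\rho=e^{\hbar/(2\sqrt3)}$, the inequalities (6) give
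$$\limsup_{\hbar\to0}\left|\int_3^{3+\delta}(N-v)\,d\lambda\right|\le\frac1{4\sqrt3\,\pi}\int_{W<3+\delta}W\,dw=\frac\delta2+o(\delta).\tag{23}$$
The last equality holds as $\delta\to0$, because $W=3+x^2+xy+y^2+\cdots$ near its minimum. By convexity in $L$, (6) also gives $2\pi\hbar N(\lambda)\to V(\lambda)$ for each $\lambda>3$.

Suppose that $k_n\ge n+1$ for all $n\ge n_0$. Fix a small $\delta$, put $I=[3+\delta/10,\,3+\delta]$, and let $\hbar\to0$ along the sequence of Proposition 1(4). For $\lambda\in I$, let $\lambda_n$ be the last eigenvalue not exceeding $\lambda$. For small $\hbar$ we have $n\ge n_0$ and $\lambda_n\ge3+\delta/20$. Hence, uniformly on $I$,
$$N(\lambda)+\tfrac12=n+\tfrac32\le k_n+\tfrac12=v(\lambda_n)+o(1)\le v(\lambda)+o(1).$$
Since $N$ is an integer, $N\le\lfloor v-\frac12+o(1)\rfloor$.

We have $V'>0$ on $I$, so the fractional part of $v$ equidistributes as $\hbar\to0$. Therefore
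$$\limsup\int_I(N-v)\,d\lambda\le-|I|=-0.9\,\delta .$$
But (23), applied to $\delta$ and to $\delta/10$, bounds the same quantity below by $-0.55\,\delta+o(\delta)$. For small $\delta$ this is a contradiction. Hence $k_n=n$ for every $n$. ∎

The Corollary follows from the Theorem, Proposition 1(2), and $t(\lambda,\hbar)=3\log\lambda+O(\lambda^{-3})$.
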